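# The Optimal Rate of Interactive Communication Over Binary Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** An interactive coding scheme lets Alice and Bob hold a conversation while an adversary flips a $p$ fraction of their bits. For non-adaptive (fixed order, fixed length) binary schemes, the threshold is known to be $p=\frac16$. We determine the optimal *rate* at every $p$ below this threshold, for the class of protocols with $k$ bits and $o(k)$ messages. It is
$$
R(p)=\begin{cases}\frac12\big(1-H(2p)\big), & 0<p\le \frac{3-\sqrt5}{8},\\[2pt] \frac12(1-6p)\log_2\frac{1+\sqrt5}{2}, & \frac{3-\sqrt5}{8}\le p<\frac16 .\end{cases}
$$
Our scheme runs in polynomial time, uses no shared randomness, and withstands a fully adaptive adversary who knows both inputs. The matching impossibility bound holds even when the parties have noiseless feedback.

## 1 Introduction

Schulman [Sch96] showed that any two-party protocol can be protected against a constant fraction of adversarial errors at the price of a constant factor in length. Such a scheme has two main parameters: the fraction $p$ of errors it tolerates, and its *rate*, the ratio of the original length to the new length. *What is the best rate at each value of $p$?*

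Work on the binary channel has concentrated on the two ends of this tradeoff. At high noise, the tolerable fraction rose from $\frac1{240}$ [Sch96] to $\frac18$ [BR11] and then to $\frac5{39}$ [EKS20]. Gupta and Zhang [GZ22] reached $\frac16$, which matches the impossibility bound of [EGH16]. They later attained $\frac16-\epsilon$ efficiently and with an unspecified positive rate [GZ23].

At low noise, Kol and Raz [KR13] and Haeupler [Hae14] studied how quickly the rate approaches its limit as $p\to0$. Haeupler and Velingker [HV17] proposed the study of protocols with large average message length. For these they obtained rate $1-\Theta(H(p))$, using an adaptive speaking order against an oblivious adversary. None of these results gives the optimal rate at any fixed $p\in(0,\frac16)$.

Even for ordinary binary codes, the optimal rate is a famous open problem. It is known, however, when the sender has noiseless *feedback*, meaning that she sees what is received. Berlekamp [Ber68] and Zigangirov [Zig76] showed that the best rate against a $\tau$ fraction of errors is then
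$$
C(\tau)=\begin{cases}1-H(\tau), & \tau\le\frac{3-\sqrt5}{4},\\ (1-3\tau)\log\varphi, & \frac{3-\sqrt5}{4}\le\tau\le\frac13,\end{cases}\qquad \varphi=\frac{1+\sqrt5}2 .
$$
A constant number of noiseless feedback bits already suffices to approach this rate [RJLP23].

We show that the same curve governs conversations with many rounds and no feedback at all: *the optimal rate is $R(p)=\frac12C(2p)$.*

### 1.1 Our Results

A *$(k,r)$-protocol* is a noiseless protocol in which every execution has at most $k$ bits, grouped into at most $r$ messages. As usual in communication complexity, the transcript so far determines who speaks next.

**Theorem 1.1.** *For every $p\in(0,\frac16)$ and $\epsilon>0$ there is a constant $K$ such that the following holds. If $r\ge1$ and*
$$k+Kr\le (R(p)-\epsilon)N,$$
*then every $(k,r)$-protocol has a non-adaptive binary simulation of length $N$ that is resilient to a $p$ fraction of adversarial bit flips with probability $1-2^{-\Omega(N/\log^3N)}$. Given oracle access to the protocol, the parties run in time polynomial in $N$.*

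**Theorem 1.2.** *Fix $p\in(0,\frac16)$ and $\epsilon>0$. For every $k$ there is a $(k,2)$-protocol such that, if $k\ge(R(p)+\epsilon)N$, every non-adaptive binary simulation of length $N$ fails with probability at least $\frac13-o(1)$ against a $p$ fraction of bit flips. This holds even with noiseless feedback.*

So $R(p)$ is the exact capacity whenever $2\le r=o(k)$. In particular, the best rate at resilience $\frac16-\epsilon$ is $3\epsilon\log\varphi\approx2.08\epsilon$ for small $\epsilon$. Gupta and Zhang showed that feedback does not improve the maximal resilience. For this class of protocols, it does not improve any point of the tradeoff.

**Remark 1.3.** The capacity is a worst case over protocols with arbitrary speaking order, as in [BKOS20]. Protocols whose order is known in advance can admit higher rates [Hae14]. When $r=\Theta(k)$, Theorem 1.1 gives a positive rate for every $p<\frac16$, but we do not determine the optimal one. Our constant $K$ is very large.

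## 2 Technical Overview

We describe the range where $R(p)=(\frac12-3p)\log\varphi$. Award one unit of credit for every $\log\varphi$ bits of the conversation that get through, and three units for every bit that the adversary flips. We need to earn half a unit per channel use.

**A first attempt.** The party whose turn it is encodes a long *packet* with a rateless random code. The listener list decodes it. A short exchange of hashes tells them when the packet has arrived and which candidate is correct. Rateless decoding of this kind is standard (see [ESSG10, SG10]), and it earns enough credit.

The flaw is that the adversary can cheaply forge the short exchange. Making the exchange longer destroys the rate.

**Letting the listener ask.** We instead run a question-and-answer protocol for the hashes *all the time*. Its core is due to Gupta and Zhang [GZ22, GZ23]. Each party walks on a tree of guesses, the answers to one question are at distance $\frac23$, and some steps are taken with probability $\frac12$.

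Our addition is that once the sender has learned the listener's hashes, she sends data in place of her questions and answers. The listener keeps asking questions. Each question names his hashes, and so it reassures her that she is sending the right packet.

**Objecting while sending data.** Random data is only at distance $\frac12$ from an answer. Replacing it by a false confirmation therefore earns us $\frac32$ units per position. But we lose two units: one for the wasted round, and one for the listener's false confidence.

To fix this, the sender watches where the listener is in his tree. When a forged confirmation could hurt, she biases her data so that it disagrees with that confirmation in $\frac23$ of the positions. The bias costs some rate. However, the listener also reads it as a weak objection and backs away, and this progress pays for the loss.

**Long conversations.** These ideas handle a constant number of packets. Their guarantee is linear in the noise, so it adds up over consecutive runs. We join runs using the tree intersection method of Ghaffari and Haeupler [GH14] and the confidence-weighted votes of [GZ23]. We double the length repeatedly, and the resulting losses in rate form a convergent series.

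## 3 Preliminaries

**Notation.** Logarithms are in base 2, $H$ is the binary entropy, and $x_+=\max\{x,0\}$. Channel bits are written as $\pm1$.

### 3.1 Noise Resilient Interactive Communication

A *non-adaptive* scheme has a fixed length $N$ and a fixed speaker for each bit. It succeeds if both parties output the transcript of the noiseless protocol. The parties may toss private coins of rational bias. The adversary is online and computationally unbounded, and she knows both inputs. In Theorem 1.1 she may also see every coin once it has been tossed.

We use standard polynomial hashing. For strings of length at most $z$, seeds and hash values of $O(\log(z/\beta))$ bits give collision probability at most $\beta$.

### 3.2 Parameters

Fix $p$ and $\epsilon$, and set
$$
\gamma=\max\{1-4p,\ 1/\varphi\},\qquad a=\log(1+\gamma),\qquad \kappa=\frac1a\log\frac{1+\gamma}{1-\gamma}.
$$
Then $0.69<a<1$. We have $\kappa\ge3$, because this is equivalent to $\gamma^2+\gamma\ge1$, and equality holds at $\gamma=1/\varphi$. Substituting in each of the two ranges of $p$ gives
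$$R(p)=a\left(\tfrac12-\kappa p\right).\tag{1}$$

Choose $\delta\le\min\{\epsilon/23,1/100\}$ with $1/\delta$ an integer. Let $n$ be a multiple of 3 that is sufficiently large in terms of $\delta$. We use the following constant-size units.

- A *block* has $m=6n^3$ bits, divided into $n^2$ *cells* of $6n$ bits.
- A *frame* has $T=2n^2$ blocks, sent alternately by Alice and Bob.
- A *packet* has $\ell=Tm/\delta$ bits.

The *signal* of a block is the vector of its $n^2$ cell averages. For signals $f$ and $g$, we write $\langle f,g\rangle$ for the average of $f(\omega)g(\omega)$ over the cells $\omega$. A *word* is a signal with entries $\pm1$, which we identify with its block.

For two blocks, let $X,Y,\omega$ be their bits and the cell at a uniformly random position. Their *score* is $m\cdot I(X;Y\mid\omega)\in[0,m]$.

## 4 Sending Data While Exchanging Inputs

This section describes one frame. Alice and Bob hold inputs $u,v\in\{0,1\}^n$, which will later be hashes.

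### 4.1 Preliminaries and Definitions

**Positions.** Each party walks on the binary tree $\{0,1\}^{\le n}$. Its *true leaf* is the other party's input.

Each party privately designates some of its leaves as *gates* and attaches a packet to each gate. Below every other leaf hangs an infinite path. A party that is $c\ge0$ steps below a non-gate leaf $s$ *claims $s$ with confidence $c$*. At all other positions its confidence is $0$.

**Questions and answers.** Consider a party $P$ with input $w$.

- At an internal node $s$, its question is a word $Q_{P,w,s}$. This question has three answers $A^0,A^1,A^{\leftarrow}$, with pairwise inner products $-\frac13$. They point to the two children and the parent of $s$.
- At a gate $s$, its question is a word $Q_{P,w,s}$. This question has two answers, a *confirmation* $U$ and a *denial* $-U$.
- When it claims $s$, its question is the *claim* $F_{w,s}$ if $P$ is Alice, and $F_{s,w}$ if $P$ is Bob. The confirmation $U$ of a claim is the claim itself. Its only answer is the denial $-U$.

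In each case the question *names* $w$ and *guesses* $s$. Questions of the last two kinds are *leaf questions*. A receiver considers only questions of the other party, and reads every claim as coming from that party.

The *reply* to a question is the answer that points from the guess toward the replier's input. At a gate equal to that input, the reply is the confirmation. A claim that guesses the replier's input has no reply.

Each word $Q_{P,w,s}$, each triple of answers, and each pair $\pm U$ forms its own *family*. We require that words from different families have inner product in $[-\delta,\delta]$. To construct them, pick a uniformly random word for each family. Obtain a triple by negating this word on each of three equal parts of the cells. There are $2^{O(n)}$ words of length $n^2$, so Hoeffding's inequality shows that a valid choice exists.

**Data.** If $W$ is a leaf question with confirmation $U$, let $\mathsf{key}(W)=-U/3$. For every other word, let $\mathsf{key}(W)=0$.

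A party at a gate may send *data*. This is a block that encodes the gate's packet and whose signal is a prescribed key. The encoding is chosen in Section 5, and this section holds for any choice. Data sent at the true leaf is *true data*, and other data is *false*.

**Moves.** To *advance* means to send data if at a gate, and to increase the confidence by one if claiming. To *step toward* a leaf means to advance if at or below that leaf, and otherwise to move one edge closer to it.

**Observations.** A party that receives a block with signal $g$ computes $o(W)=(1-\delta)\langle g,W\rangle$ for each word $W$. For a confirmation $U$, let $\rho$ be the maximum of $o(W)$ over questions $W\ne U$, and define
$$b(U)=\min\left\{1,\ -\tfrac32o(U),\ 1-\tfrac32\rho\right\}_+ .$$

Let $[W,W']$ be $\langle W,W'\rangle$ for words in one family and $0$ for words in different families. Extend this linearly to keys. Suppose that the sent block had signal $f$ and that an $\alpha$ fraction of it was flipped. Then
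$$o(W)+o(W')\le1+[W,W']\le 1\quad\text{for }W\ne W',\tag{2}$$
$$|o(W)-[f,W]|\le2(\alpha+\delta).\tag{3}$$
Indeed, the average of $|W+W'|$ is $1+\langle W,W'\rangle$, and the average of $|f-g|$ is at most $2\alpha$.

### 4.2 Formal Protocol

> **Protocol 1: One Frame**
>
> Both parties start at the root, and Alice sends her question. On receiving a block, a party applies the rules below. Here its *last block* is the last one it sent. Unless a rule makes it send data or a reply, it then sends the question of its current position.
>
> **Rule 1.** *The last block was the question of an internal node.* If an answer $A$ of that question has $o(A)>\frac13$, then with probability $\frac12(3o(A)-1)$ move as $A$ directs. Ignore $\leftarrow$ at the root.
>
> **Rule 2.** *The last block was a leaf question with confirmation $U$.* If $o(U)>\frac13$, advance with probability $\frac12(3o(U)-1)$, using signal $0$ for any data. If $b(U)>0$, move to the parent with probability $b(U)$.
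>
> **Rule 3.** *The last block was data, sent at gate $s$.* Call all answers, and all questions naming $s$, *acceptable*. Let $W$ be an acceptable word maximizing $o(W)$. If $o(W)>\frac13$, then with probability $\min\{1,3o(W)-1\}$ send data with signal $\mathsf{key}(W)$.
>
> **Rule 4.** *A question $W$ has $o(W)>\frac23$, and it is neither the $U$ of Rule 2 nor acceptable under Rule 3.* The rule *fires* with probability $3o(W)-2$. If it fires, let $w'$ be the input that $W$ names.
> - If $w'$ is a gate, or $W$ is a claim guessing the party's own input, then with probability $\frac12$ step toward $w'$, using signal $\mathsf{key}(W)$ for any data.
> - Otherwise, send the reply to $W$.
>
> After block $T$, the receiver applies the rules but does not transmit its next block.

By (2) and the definition of $b$, at most one of the listed actions has positive probability.

### 4.3 Analysis

Let $e$ be the number of flips in the frame. Let $D$ be the sum, over true data blocks, of the score between the sent and the received block. Let $c_P$ be the final confidence of party $P$. Set $\sigma_P=c_P$ if $P$ ends by claiming its true leaf, and $\sigma_P=-c_P$ otherwise.

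**Theorem 4.1.** *For every online adversary and each party $P$:*

*(a) If neither true leaf is a gate, then $\mathbb E[m\sigma_P+\kappa e]\ge(\frac12-4\delta)Tm$.*

*(b) If exactly one true leaf is a gate, then $\mathbb E[D/a-mc_P+\kappa e]\ge(\frac12-4\delta)Tm$.*

Define the *credit* of a block to be
$$\theta=I/a+\kappa\alpha+3\delta,$$
where $mI$ is the score if the block is true data, and $I=0$ otherwise. Since $\kappa\ge3$, inequality (3) gives
$$\theta\ge\tfrac32\,|o(W)-[f,W]|\quad\text{for every word }W.\tag{4}$$
True data satisfies three further bounds.

**Claim 4.2.** *For a true data block with signal $f$:*

*(i) $\theta\ge\frac23$.*

*(ii) If $f=0$, then $\theta\ge1+\frac16(3o(W)-1)_+$ for every word $W$.*

*(iii) If $f=-U/3$, then $\theta\ge1-\frac13b(U)$.*

*Proof.* Within a cell, compare the law of $(X,Y)$ with the law that keeps $Y$ and draws $x$ with probability $(1+\gamma xY)/2$. Discarding $Y$ cannot increase the relative entropy between these laws. Averaging over cells gives
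$$I\ge\mathbb E\log(1+\gamma XY)-\mathbb E\log(1+\gamma Xg(\omega)).$$
The first expectation equals $a(1-\kappa\alpha)$. Therefore
$$\theta\ge1+3\delta-\frac{\mathbb E\ln(1+\gamma Xg(\omega))}{\ln(1+\gamma)}.\tag{5}$$
Since $\gamma/\ln(1+\gamma)$ is increasing and $1/\varphi\le\gamma<1$, we have
$$\frac{\gamma^2}{2\ln(1+\gamma)}>\frac38,\qquad \mu:=\frac{\gamma}{3\ln(1+\gamma)}\in(0.42,\,0.5).$$

Suppose $f=0$. Then $X$ is balanced in each cell, so (5) gives $\theta\ge1+\frac38\mathbb E g^2\ge1+\frac38o(W)^2$. Part (ii) follows from $\frac38x^2-\frac16(3x-1)=\frac1{24}(3x-2)^2$.

Now suppose $f=-U/3$, and put $t=-U(\omega)g(\omega)$. Then (5) reads $\theta\ge1+3\delta+\mathbb Eh(t)$, where
$$
h(t)=-\frac{\frac23\ln(1+\gamma t)+\frac13\ln(1-\gamma t)}{\ln(1+\gamma)}
=\frac{-\frac12\ln(1-\gamma^2t^2)-\frac13\operatorname{artanh}(\gamma t)}{\ln(1+\gamma)} .
$$
We bound this in three ways.

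- By Gibbs' inequality, $h\ge-(1-H(\frac13))/a>-0.12$. So $\theta\ge1-\frac13$, which completes (i).
- By convexity, $h(t)\ge-\mu t$. So $\theta\ge1-\frac13(-\frac32o(U))_+$.
- We always have $h(t)-t/2\ge-0.62$. We also have $h(t)+t/2\ge-0.01$: the left side is nonnegative for $t\ge0$, and at least $\frac38t^2-0.08|t|$ for $t<0$. For a question $W\ne U$, we have $gW=t$ on the cells where $W=-U$, and $gW=-t$ on the rest. The former are at most a $0.505$ fraction. Hence $\mathbb Eh(t)-\frac12\langle g,W\rangle\ge-0.505\cdot0.62-0.01>-\frac13$. So $\theta\ge1-\frac13(1-\frac32\rho)$.

The term $3\delta$ covers the difference between $o(W)$ and $\langle g,W\rangle$. Together, the three bounds give (iii). ∎

**The potential.** Let $\psi_P$ be the confidence of $P$ if it is at or below its true leaf, and minus its distance from that leaf otherwise.

In setting (a), let $P'$ be the other party. Following [GZ22], put
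$$\Phi=\psi_P+\min\{\psi_{P'},0\}.$$
In setting (b), let $S$ be the party whose true leaf is a gate, and let $L$ be the other. Put
$$\Phi=\psi_S+\chi,\qquad \chi=\begin{cases}0&\text{if $L$ is at an internal node,}\\ -\frac13-c&\text{if $L$ is $c\ge 0$ steps below any leaf.}\end{cases}$$

Each block has a *value* $V$, given by the first line of this table that applies to it.

| Case | Block | $V$ |
|---|---|---|
| 1 | True data, when the receiver's last block was a word $W$ | $1$ if its signal is $\mathsf{key}(W)$, and $\frac12$ otherwise |
| 2 | A word, when the receiver's last block was true data | $\frac12$ |
| 3 | A useful word | $\frac12$ |
| 4 | A question | $0$ |
| 5 | An answer, when the receiver's last block was false data | $-1$ |
| 6 | Anything else | $-\frac12$ |

A word is *useful* if it is an answer of the question that was the receiver's last block. In setting (a), the claim $F_{u,v}$ is also useful when it is sent to $P$ and the last block of $P$ was $F_{u,v}$.

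When a block is received, the *gain* $\Gamma$ is the change in $\Phi$ plus the value of the next block.

**Lemma 4.3.** *For every history and every corruption of a block of value $V$,*
$$\mathbb E[\Gamma]+\theta\ge V+\tfrac12,$$
*where the expectation is over the receiver's coins.*

We first use the lemma, and then prove it in Section 4.3.1.

*Proof of Theorem 4.1.* Sum the lemma over the $T$ blocks. Initially $\Phi\ge-2n$. The first block has value $0$, and the final, untransmitted block has value at most $1$. Thus
$$\mathbb E\Big[\Phi_{\rm end}+\sum\theta\Big]\ge T/2-2n-1\ge(\tfrac12-\delta)T.$$
Also $m\sum\theta=D/a+\kappa e+3\delta Tm$. In setting (a), $D=0$ and $\Phi_{\rm end}\le\sigma_P$. In setting (b), $\Phi_{\rm end}\le-c_S-c_L$. ∎

#### 4.3.1 Proof of Lemma 4.3

A move changes $\Phi$ by at most $1$, and every question has nonnegative value. This gives the following general bounds.

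- If the receiver takes no action and asks its question, then $\Gamma\ge0$.
- An action under Rule 1 or 2 has $\Gamma\ge-1$.
- An action under Rule 3 has $\Gamma\ge-\frac12$.
- When Rule 4 fires, the expected gain is at least $-\frac12$ if the incoming block was sent as a word, and at least $-1$ in any case.

We say that a rule *loses at most $x$* if $\mathbb E[\Gamma]\ge-x$ when it applies. Let $f$ be the sent signal. When $f$ is a word, write $o=o(f)$. In that case (4) gives $\theta\ge\frac32(1-o)$, and (2) gives $o(W)\le1-o$ for every other word $W$.

**Case 1: true data, after a word.** The receiver is $L$, and any word he sends next has value $\frac12$. Let $\Delta=\frac12-\Gamma$. We must show that $\theta\ge V+\mathbb E[\Delta]$.

Taking no action has $\Delta=0$, and a move under Rule 1 has $\Delta\le\frac13$. Advancing has $\Delta=1$, since either $\chi$ drops by one or $L$ sends data of value $-\frac12$. Moving to the parent under Rule 2 has $\Delta\le-\frac13$.

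If Rule 4 applies to a question $W$, then $[f,W]\le0$. So (4) gives $\theta\ge\frac32o(W)=1+\frac12(3o(W)-2)\ge1+\mathbb E[\Delta]$. Otherwise there are three possibilities.

- *$V=\frac12$.* A harmful action is triggered by a word $W$ with $[f,W]\le0$. Then $\mathbb E[\Delta]\le\frac12(3o(W)-1)\le\theta-\frac12$ by (4). If there is no harmful action, use Claim 4.2(i).
- *$V=1$ and the last word of $L$ was not a leaf question.* Then $f=0$ and only Rule 1 can apply. Use Claim 4.2(ii).
- *$V=1$ and the last word of $L$ had confirmation $U$.* Then $f=-U/3$. If $o(U)>\frac13$, then (4) gives $\theta\ge\frac32(o(U)+\frac13)=1+\mathbb E[\Delta]$. Otherwise $\mathbb E[\Delta]\le-\frac13b(U)$, and we use Claim 4.2(iii).

**Case 2: a word, after true data.** It suffices to show $\mathbb E[\Gamma]\ge\frac12(3o-1)$. The receiver is $S$ at her true leaf, so $f$ is acceptable. Any data she sends has value at least $\frac12$.

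- If $o>\frac12$, then $f$ is the maximizer in Rule 3. She sends data of value $1$ with probability $\min\{1,3o-1\}\ge\frac12(3o-1)$.
- If $\frac13<o\le\frac12$, she sends data with probability at least $3o-1$.
- If $o\le\frac13$, only Rule 4 can do harm. It loses at most $\frac12(3(1-o)-2)=\frac12(1-3o)$.

**Case 3: a useful word.** Again it suffices to show $\mathbb E[\Gamma]\ge\frac12(3o-1)$.

First, obeying $f$ has gain at least $1$. For the useful claim, obeying raises $\psi_P$. A useful answer is the reply to the receiver's actual question, so it points toward the true leaf. In setting (a), its receiver has $\psi<0$, because $F_{u,v}$ gets no reply. In setting (b), its receiver is $S$, because $S$ never replies to a question naming one of her gates. So either $\Phi$ rises by one, or $S$ is at her true leaf and sends data of value $1$.

If $o>\frac13$, the receiver obeys $f$ with probability at least $\frac12(3o-1)$. For a denial, this follows from $\rho\le1-o$.

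If $o\le\frac13$, every rule loses at most $\frac12(1-3o)$. For Rule 1, any other answer $A$ has $o(A)\le\frac23-o$ by (2). For Rule 2, the action opposite to $f$ has probability at most $(-\frac32o)_+$. Rule 4 is bounded as in Case 2.

**Case 4: any other question.** It suffices to show $\mathbb E[\Gamma]\ge\frac32o-1$.

Suppose $o>\frac23$. One situation is special: we are in setting (a), $f=F_{u,v}$, and the receiver is $P'$ with $\psi_{P'}\ge0$. Then $P'$ sends $F_{u,v}$ whatever its coins are. This word is useful, so $\Gamma=\frac12$.

In every other situation, Rule 4 applies to $f$. Indeed, a false gate does not accept a question that names the sender's actual input. Also, $f$ equals the receiver's $U$ only if both parties sent $F_{u,v}$, which is either Case 3 or the special situation.

When the rule fires, the expected gain is at least $\frac12$. If the receiver replies, the reply is useful. If it may step instead, then it is $S$ in setting (b), or it is $P$ or a party with $\psi<0$ in setting (a). The step then raises $\Phi$ by one or produces data of value $1$. Hence $\mathbb E[\Gamma]\ge\frac12(3o-2)$.

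Suppose $o\le\frac23$. Apart from the backward move of Rule 2, a harmful action is triggered by a word $W\ne f$. It loses at most $\frac12(3o(W)-1)\le1-\frac32o$. The backward move has probability $b(U)\le1-\frac32o$, since either $\rho\ge o$ or $U=f$.

**Case 5: an answer, after false data.** Only Rules 3 and 4 can apply, so $\mathbb E[\Gamma]\ge-\frac12$.

**Case 6: anything else.** Here $f$ is an answer or a key. We show that every rule loses at most $\theta$.

- Suppose the receiver's last block was a question. Then $f$ is an answer of a different question, or the signal of false data. The latter is $0$ or the key of a question that does not name the receiver's input. So $[f,W]=0$ for each word $W$ that Rule 1 or 2 expects. These rules lose at most $\frac32|o(W)|\le\theta$.
- Suppose the receiver's last block was data. Then $f$ is a key, so $[f,W]\le\frac13$ for all $W$. Rule 3 loses at most $\frac12(3o(W)-1)\le\theta$.
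- Every question $W$ has $[f,W]\le0$. So Rule 4 loses at most $3o(W)-2\le\frac32o(W)\le\theta$. ∎

## 5 Binary Interactive Protocol of Rate $R(p)$

We now prove Theorem 1.1.

### 5.1 Preliminaries and Definitions

In this section, a *transcript* is a sequence of packets. A party's *instructions* assign to every transcript one of "send packet $\xi$", "listen" or "stop". A transcript is *consistent* with them if each of its packets is either the prescribed packet or follows an instruction to listen. It is *complete* for the party if the next instruction is to stop.

Two sets of instructions are *compatible* if, in the noiseless execution, one party sends and the other listens at each step until both stop. The transcripts consistent with both are then exactly the prefixes of this *true transcript*.

As in [HV17], cut each message of a $(k,r)$-protocol into packets and pad the last packet of each message. This gives compatible instructions whose true transcript has at most $k/\ell+r$ packets.

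A party's *tree* is a nonempty, prefix-closed set of transcripts consistent with its instructions. For compatible instructions, the two parties' trees intersect in a path. We call its deepest node the *frontier*.

**Definition 5.1.** A *session* of length $N$, size $q$ and loss $\beta$ is a non-adaptive $N$-bit protocol that can be run on any instructions. Each party outputs a tree with at most $q$ nodes. It also outputs *votes* for consistent complete transcripts, with nonnegative weights totalling at most $N/2$. For all compatible instructions, all online adversaries and each party $P$, we require
$$\mathbb E\left[d\ell/a+\Sigma_P+\kappa e\right]\ge(\tfrac12-\beta)N.$$
Here $d$ is the depth of the frontier and $e$ is the number of flips. The term $\Sigma_P$ is the weight of $P$'s votes for the true transcript minus the weight of its other votes.

Our shortest session has $1/\delta^2$ frames, so its length is $N_0=\ell/\delta$. It uses a codebook with a block $\mathsf C_{i,f}(\xi)$ of signal $f$ for every key $f$, packet $\xi$ and index $i\le N_0/2m$. A party whose $i$th block is data with signal $f$ and packet $\xi$ sends $\mathsf C_{i,f}(\xi)$.

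The receiver gives each packet $\xi$ the maximum over $f$ of the score between $\mathsf C_{i,f}(\xi)$ and the $i$th received block. It does this for every received block. Its *list* consists of the packets whose total so far is at least $(1+\delta)\ell$. Scores are nonnegative, so lists only grow.

**Claim 5.2.** *There is a codebook for which every list has fewer than $\Lambda=2/\delta^2$ packets.*

*Proof.* Choose each $\mathsf C_{i,f}(\xi)$ independently and uniformly among the blocks with signal $f$. Fix all $\ell/2\delta$ bits that a party receives.

In one cell there are at most $6n+1$ possible joint types. A type with mutual information $I$ has probability at most $(6n+1)2^{-6nI}$. There are $2^{O(n)}$ keys, so the score $z$ given to a packet in one block satisfies
$$\mathbb E[2^z]\le2^{O(n)}(6n+1)^{2n^2}=2^{o(m)}.$$
By independence and Markov's inequality, a packet is listed with probability at most $2^{-\ell-\delta\ell/2}$. Take a union bound over received strings and sets of $\Lambda$ packets. The probability of failure is at most $2^{\ell/2\delta-\Lambda\delta\ell/2}<1$. ∎

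A *digest* of a tree consists of a fresh hash seed and the hashes of all its nodes. Given a digest $s$, a party defines $\mathsf{node}(s)$ to be a deepest node of its own tree whose hash appears in $s$. If there is no such node, or $s$ is malformed, it uses the root. Barring collisions, the other party's digest yields the frontier.

The next claim is a version of the tree intersection protocol of [GH14].

**Claim 5.3.** *Suppose two trees with at most $q$ nodes each intersect in a path. There is a noiseless protocol with a fixed speaking order in which both parties find the frontier with probability at least $1-1/q$. It uses $J(q)$ packets, where $J(q)=2$ if $q\le\sqrt\ell$, and $J(q)=O(\log^2q)$ otherwise, with an absolute implied constant.*

*Proof.* If $q\le\sqrt\ell$, a digest with collision probability $q^{-4}$ per pair fits in one packet. The parties exchange digests.

Otherwise, they take all bit prefixes of their transcripts. This gives binary trees with at most $q\ell\le q^3$ nodes. For compatible instructions, which is the only case we use, these trees also intersect in a path, because one party prescribes each true packet.

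Alice searches for the end of this path. She keeps a connected set of candidates in her tree, and picks an edge that leaves at least a quarter of them on each side. The end of the path lies below this edge exactly when the edge's lower endpoint is in Bob's tree. She tests this by sending a fresh $O(\log q)$-bit hash of that endpoint, and Bob says whether any of his nodes matches.

After $O(\log q)$ tests, she rounds the result down to a whole number of packets and sends its hash. A union bound controls the collisions. ∎

We let each party output some node of its own tree on *every* transcript of this protocol, using the root by default.

### 5.2 Formal Protocol

> **Protocol 2: The Base Session**
>
> At any time, a party's tree consists of the consistent transcripts of at most $1/\delta$ packets in which every packet that it listens to is on its list. In each of the $1/\delta^2$ frames, each party does the following.
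>
> 1. It takes a fresh digest of its tree, padded to $n$ bits, as its input.
> 2. It makes $s\in\{0,1\}^n$ a gate with packet $\xi$ if its instruction at $\mathsf{node}(s)$ is to send $\xi$.
> 3. It runs Protocol 1.
> 4. If it ends by claiming $s$ with confidence $c$, and $\mathsf{node}(s)$ from step 2 is complete, it votes for that transcript with weight $mc$.
>
> It outputs its final tree and its votes.

These trees have at most $q_0=\Lambda^{1+1/\delta}$ nodes, a bound independent of $n$. Digests of $O_\delta(\log n)\le n$ bits therefore make the probability of any collision in a frame at most $\delta$.

> **Protocol 3: A Chain of $M$ Sessions**
>
> We are given a session of size $q$. Each party starts with the tree consisting of the root. The following is repeated $M$ times.
>
> 1. The parties toss fresh coins and form new instructions. These say to run Claim 5.3 on the current trees, with size bound $Mq$, and then to follow the original instructions from the node found.
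> 2. They run the given session on the new instructions.
> 3. Each party considers every transcript in its output that contains a full run of Claim 5.3. It replaces that run by the node the run yields. It adds the resulting transcripts to its tree, and it translates its votes in the same way.
>
> Each party outputs its final tree and all its votes.

### 5.3 Analysis

**Lemma 5.4.** *Protocol 2 is a session of length $N_0$, size $q_0$ and loss $11\delta$.*

*Proof.* Confidences are at most $T/2$, so the votes weigh at most $N_0/2$.

Consider a frame whose digests have no collision. If the frontier is the whole true transcript, neither true leaf is a gate. Theorem 4.1(a) applies, and the frame adds at least $m\sigma_P$ to $\Sigma_P$. Otherwise exactly one true leaf is a gate, and its packet is the next true packet. Theorem 4.1(b) applies, and the frame adds at least $-mc_P$.

A frame with a collision adds at least $-Tm/2$. Let $D_{\rm tot}$ be the sum of $D$ over the frames without collisions. Then
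$$\mathbb E[D_{\rm tot}/a+\Sigma_P+\kappa e]\ge(\tfrac12-5\delta)N_0 .$$

It remains to bound $D_{\rm tot}$ in terms of the final depth $d$. If $d=1/\delta$, then $D_{\rm tot}\le N_0=d\ell$. Otherwise, fix $i\le d$ and consider the frames that begin with the frontier at depth $i$. All true data in them encodes the next true packet. That packet is not on the listener's list when the last of these frames begins. So these frames contribute at most $(1+\delta)\ell+Tm=(1+2\delta)\ell$.

In both cases $D_{\rm tot}\le(d+1)(1+2\delta)\ell\le d\ell+4\delta N_0$. The lemma follows since $4/a<6$. ∎

**Lemma 5.5.** *Apply Protocol 3 to a session of length $N'$, size $q$ and loss $\beta$. The result is a session of length $MN'$, size $Mq$ and loss*
$$\beta'=\beta+\frac1{Mq}+\frac{J(Mq)\,\ell}{aN'}.$$
*Moreover, the increase $Y_i$ of $d\ell/a+\Sigma_P+\kappa e$ in repetition $i$ has expectation at least $(\frac12-\beta')N'$, conditioned on any past.*

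*Proof.* The trees remain consistent and prefix-closed, and each repetition adds fewer than $q$ nodes to each tree.

With probability at least $1-1/Mq$, the coins in step 1 are such that Claim 5.3 succeeds. The new instructions are then compatible, and their true transcript translates to the original true transcript. If the session reaches depth $d'$, the frontier advances by at least $d'-J(Mq)$. So for such coins,
$$\mathbb E[Y_i]\ge(\tfrac12-\beta)N'-J(Mq)\ell/a .$$
For all other coins, $Y_i\ge-N'/2$, because the frontier never retreats. Averaging gives the bound on $Y_i$, and summing over $i$ gives the loss. ∎

**Lemma 5.6.** *For every $j\ge0$ there is a session of length $N_j=2^jN_0$, size $q_j=2^jq_0$ and loss $19\delta$. It runs in time polynomial in $N_j$, given oracle access to the instructions.*

*Proof.* Start with Lemma 5.4 and apply Lemma 5.5 repeatedly with $M=2$. The total additional loss is at most
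$$\sum_{j\ge0}\left(\frac1{q_{j+1}}+\frac{\delta\,J(q_{j+1})}{a\,2^j}\right).$$
The first terms sum to $1/q_0\le\delta$. The second terms with $q_{j+1}\le\sqrt\ell$ sum to at most $4\delta/a<6\delta$. The remaining terms are bounded by a tail of a convergent series that does not depend on $n$. This tail starts arbitrarily late as $n$ grows, so it is at most $\delta$ for large $n$.

The base session has constant size, and its words and codebook can be found by exhaustive search. Evaluating the new instructions of Protocol 3 takes polynomial time and at most one call to the original instructions. So level $j$ makes $O(2^j)$ calls, and its running time satisfies $t_{j+1}\le2t_j+\operatorname{poly}(2^j)$. ∎

*Proof of Theorem 1.1.* Take $K\ge\ell$ large. The hypothesis implies $N\ge K$, so we may assume that $N$ is as large as needed.

Choose $j$ with $\log^3N\le N_j<2\log^3N$. Run Protocol 3 with $M=\lfloor N/N_j\rfloor$ copies of the session from Lemma 5.6, and pad the result to length $N$. Each party outputs the transcript to which it gave the most weight. The running time is polynomial in $N$.

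Since $Mq_j=\Theta(N)$, we have $J(Mq_j)=O(\log^2N)$. So Lemma 5.5 applies with $\beta'\le20\delta$. Each repetition advances the frontier by at most $2q_j$, and hence $|Y_i|=O(N_j)$. By Azuma's inequality, with probability $1-2^{-\Omega(M)}$ both parties satisfy
$$d\ell/a+\Sigma_P+\kappa e\ge(\tfrac12-22\delta)N.$$
Now $d\ell\le k+\ell r\le(R(p)-\epsilon)N$ and $e\le pN$. By (1),
$$\Sigma_P\ge(\epsilon/a-22\delta)N>0 .$$
So the true transcript holds a strict majority of each party's votes. ∎

## 6 The Matching Impossibility Bound

The attack combines Berlekamp's volume and three-message arguments [Ber68]. To handle randomized schemes, we sample from the posterior distribution, as in the attacks on causal channels in [DJLS13].

*Proof of Theorem 1.2.* In the noiseless protocol, Alice sends one bit that names a party. That party then sends a string of $k-1$ bits.

In any simulation, some party sends at most $\nu=\lfloor N/2\rfloor$ bits. Call this party the sender, and pad so that it sends exactly $\nu$ bits. Let Alice's bit name the sender, let the sender's string $x$ be uniform, and fix the listener's string. Set
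$$\tau=\min\Big\{2p,\tfrac{3-\sqrt5}4\Big\},\quad t=\Big\lceil\nu\,\tfrac{1-6p}{1-3\tau}\Big\rceil,\quad w=\lfloor\tau t\rfloor-1,\quad B=\Big\lceil\tfrac{\nu-t}3\Big\rceil .$$
Then $t\le\nu$, $w+B\le pN$, and $t(1-H(\tau))=R(p)N+O(1)$.

**First stage.** The adversary flips a uniformly random set of $w$ of the sender's first $t$ bits. Let $Z$ consist of all the bits that the listener has sent and received by then.

Fix both parties' coins. Then a received string determines $Z$, and a received string together with $x$ determines the flipped set. So any guess of $x$ from $Z$ is correct with probability at most
$$\frac{2^t}{2^{k-1}\binom tw}\le2^{-\epsilon N+o(N)}.$$

The adversary now samples two more copies of the sender, each consisting of a string and coins, independently from their distribution given $Z$. By the bound above, the three strings are distinct with probability $1-o(1)$.

Given $Z$, the three copies are independent and identically distributed. They are also independent of the listener's coins, because the likelihood of $Z$ is a product of one factor for each party.

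**Second stage.** The adversary runs all three copies and delivers the majority of their next bits. Each such step contradicts at most one copy. If two copies have each been contradicted at least $B$ times, she switches to following the copy that has just reached $B$.

At least two copies end with at most $B$ contradictions. This is clear if she never switches. If she does switch, the followed copy has exactly $B$, and the third copy has at most $\nu-t-2B\le B$.

When the strings are distinct, the listener's output is wrong for at least one of these two copies. The procedure is symmetric in the three copies. Hence, with probability at least $\frac13-o(1)$, the real sender is contradicted at most $B$ times and the listener is wrong. On this event the attack uses at most $w+B\le pN$ flips, so stopping it at the budget does not affect the event.

The argument allows the sender's bits to depend on everything the listener has received. It therefore also applies with feedback. ∎
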